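# First L²-Betti numbers of quasi-projective groups and the higher-order degrees of plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the fundamental groups of smooth quasi-projective varieties that have positive first L²-Betti number. This extends the theorem of Gromov and Arapura–Bressler–Ramachandran to open varieties and answers the question of Friedl and Suciu on free products. We also classify the epimorphisms from such groups to ℤ whose kernel has positive first L²-Betti number. Finally, we determine the higher-order degrees of every affine plane curve in terms of a single pencil. As an application we solve a problem of Leidy and Maxim on Zariski pairs.

## 1. Introduction

A group is *quasi-projective* if it is the fundamental group of a smooth connected complex quasi-projective variety. A *lattice* will mean a group isomorphic to a lattice in PSL₂(ℝ).

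Let C={f=0}⊂ℂ² be a reduced curve, U=ℂ²∖C, G=π₁U and ψ=f_*:G→ℤ. Let G^{(n)} be the rational derived series of G. Put Γ_n=G/G^{(n+1)} and Λ_n=ker(Γ_n→ℤ). The *higher-order degrees* of Leidy and Maxim [LM1] are

$$\delta_n(C)=\operatorname{rank}_{\mathbb Q\Lambda_n}H_1(G^{(n+1)};\mathbb Q).$$

They are L²-Betti numbers [FLM], and their analogue for the universal cover is b₁⁽²⁾(ker ψ). They were introduced to restrict the possible groups G and to distinguish curves.

### Previous results

- A compact Kähler group with b₁⁽²⁾>0 is commensurable to a surface group, and no Kähler group is a nontrivial free product [Gr, ABR].
- For open varieties, first L²-Betti numbers of abelian covers are governed by pencils [A, LL]. Friedl and Suciu asked whether free factors of quasi-projective groups are quasi-projective [FS, Question 8.1]. Free products were treated under formality hypotheses in [DPS]. Biswas and Mj answered the question under additional hypotheses on the factors [BM, Theorem 5.13].
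- For curves of degree m, the bound δ_n≤m(m−2) was known under conditions at infinity [LM1, EM]. Vanishing was characterized for transversal unions [EM, CE1]. Leidy and Maxim asked for a Zariski pair distinguished by some δ_k but not by the earlier degrees [LM2, §3].

### New results

**Theorem A.** *A quasi-projective group G satisfies b₁⁽²⁾(G)>0 if and only if it has a finite normal subgroup K such that G/K is a lattice.*

**Corollary 1.** *A quasi-projective group with infinitely many ends is virtually free. If G₁∗G₂ is quasi-projective and both factors are nontrivial, then G₁ and G₂ are free products of cyclic groups. In particular they are quasi-projective.*

**Theorem B.** *Let G be quasi-projective, ψ:G→ℤ an epimorphism and N=ker ψ. Then b₁⁽²⁾(N)>0 if and only if G has a normal subgroup K such that G/K is a lattice and K∩N is finite. In that case either K is finite and b₁⁽²⁾(N)=∞, or K is virtually ℤ and*

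$$b_1^{(2)}(N)=\frac{[\mathbb Z:\psi(K)]\,|\chi(G/K)|}{|K\cap N|}.$$

Neither theorem assumes that G has any nontrivial finite quotient or linear representation beyond those coming from ψ. Pencils and their fibre groups are defined in §2.

**Theorem C.** *Let C be any reduced affine plane curve, and let N=ker ψ.*

1. *If δ₁=0, then δ_n=0 for all n≥1. If δ₁≠0, then U has a pencil with fibre group K such that, for all n≥1,*
$$\delta_n=\begin{cases}\delta_1&\text{if }K\cap N\subset G^{(n+1)},\\0&\text{otherwise.}\end{cases}$$
2. *If C is reducible, then δ₁∈{0,δ₀}.*
3. *Let C be irreducible, so that δ₀ is the degree of its Alexander polynomial. Let p,q≥2 range over the coprime pairs with (p−1)(q−1)=δ₀. Then:*
   - *δ₁=δ₀−1 if f=u^p+v^q for some such pair and some polynomials u,v;*
   - *failing that, δ₁=δ₀−2 if u^p+v^q=f^a w^{pq} for some such pair, some a≥1 and some polynomials u,v,w with u,v coprime and nonconstant;*
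   - *in all other cases δ₁=0.*

**Corollary 2.**

1. *For every curve of degree m≥2 and every n≥1, either δ_n=∞ or δ_n≤m(m−2). The first case requires the general fibre of f to be disconnected.*
2. *For a line arrangement, δ_n=δ₀ for all n. Hence all higher-order degrees are combinatorial.*
3. *There is a Zariski pair of irreducible curves with equal Alexander polynomials and different δ₁.*

We do not decide whether the sequence in Theorem C(1) can first vanish at an arbitrarily large index.

The main step is Theorem 3.1. As in Gromov's proof, we find L² holomorphic 1-forms whose wedge products vanish. To avoid analysis at the boundary of an open variety, we sweep the variety out by curves. We then obtain both the forms and the vanishing from one fact: nonnegative superharmonic functions on the parameter curve are constant.

## 2. Tools

A *pencil* on a smooth variety X is a surjective morphism g:X→Σ to a smooth curve, with connected general fibre. Its *fibre group* K is the image in G=π₁X of the fundamental group of a general fibre. Give each point of Σ the gcd of the multiplicities of the components of its fibre. Then K is finitely generated and normal, and

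$$Q:=G/K=\pi_1^{\rm orb}(\Sigma)$$

[CKO, CE2]. The group Q is either a lattice or virtually abelian. We call the pencil *hyperbolic* in the first case.

We use the following results.

**(L)** [GM] A general hyperplane section of X is connected and π₁-surjective if dim X≥2. It has the same fundamental group if dim X≥3. Thus every quasi-projective group is the group of a surface.

**(G)** [Ga, Théorème 6.8] Suppose a countable group has an infinite normal subgroup of infinite index with finite b₁⁽²⁾, for example a finitely generated one. Then its own b₁⁽²⁾ is zero. Also, amenable groups have b₁⁽²⁾=0, and lattices have b₁⁽²⁾=−χ>0 [Lü].

**(A)** [A, ACM] Every positive-dimensional component of {ξ∈Hom(G,ℂ\*) : H¹(G;ℂ_ξ)≠0} is pulled back from a component of the corresponding set for Q, for some hyperbolic pencil g. It is a translate of g\*H¹(Σ;ℂ\*).

**(R)** [R, Theorem A] with [BNS, Theorem B1]. If G/G₁ is abelian and G₁ is not finitely generated, then some nonzero homomorphism G→ℝ vanishes on G₁ and on the fibre group of a hyperbolic pencil.

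We need (R) only in Theorem B, and only when ψ is not induced by a morphism to ℂ\*. In particular it is not needed for plane curves.

By (G) applied to Q:

**(2.1)** If ψ:G→ℤ is onto with finitely generated kernel, then ψ(K)≠0 for every hyperbolic pencil.

For an epimorphism from a finitely generated group N to an infinite group Λ, put

$$\beta(N\to\Lambda)=\dim_\Lambda Z^1(N;\ell^2\Lambda)-1,$$

where dim_Λ is von Neumann dimension. Then β(N→N)=b₁⁽²⁾(N).

## 3. A fibration theorem

Let X be a smooth quasi-projective surface and G=π₁X. Let f be a rational function on X whose general fibre F, with base points removed, is connected. Let Λ be the image of π₁F in G. Assume one of the following:

- **(a)** Λ=G;
- **(b)** f is a morphism X→ℂ\* and Λ=ker(f_*:G→ℤ).

**Theorem 3.1.** *If b₁⁽²⁾(Λ)>0, then a blow-up of X has a pencil whose fibre group K meets Λ in a finite group.*

The proof occupies the rest of this section. Note that Λ is finitely generated and nonamenable, so F is hyperbolic.

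### 3.1. The family of covers

Delete the base points and finitely many fibres to obtain f:X°→B⊂ℂ\*, the complement of an étale multisection in a smooth projective family of curves. Let Y be the preimage of X° in the universal cover of X.

Put B̂=B in case (a), and B̂={z∈ℂ : e^z∈B} in case (b). Then f lifts to Y→B̂. Each fibre R_b is a connected Λ-cover of a curve F_b. Since B̂ is the complement of a closed discrete set in ℂ,

**(3.1)** every nonnegative superharmonic function on B̂ is constant.

Take a small disc Δ around any point of B̂, with coordinate b centred there. Write F=F₀ and R=R₀. Smooth compactly supported Beltrami differentials span the tangent space to the Teichmüller space of F. So the family has a smooth trivialization F×Δ in which the (1,0)-forms are spanned by

$$db\quad\text{and}\quad d\zeta+\mu_b\,d\bar\zeta .$$

Here ζ is a local coordinate on F. The coefficient μ_b is smooth, holomorphic in b and supported in a fixed compact subset of F, and μ₀=0. We lift this trivialization to Y|_Δ=R×Δ. The discs {x}×Δ are complex curves.

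Give R the lifted hyperbolic metric and let D=W^{1,2}(R). The space C_c^∞(R) is dense in D.

**Lemma 3.2.** *We have ‖u‖₂≤C‖du‖₂ for u∈D. We also have ‖ω‖_∞≤C‖ω‖₂ for L² holomorphic 1-forms ω on R_b, uniformly for small b.*

*Proof.* Choose a connected domain Φ⊂R consisting of a relatively compact part and one vertical half-strip over each cusp of F. Choose it so that its translates cover R with bounded multiplicity, and so that Φ overlaps sΦ for s in a finite generating set of Λ. The Poincaré inequality holds on Φ. In the strips it follows from Hardy's inequality

$$\int_1^\infty|u(y)-u(1)|^2y^{-2}dy\le4\int_1^\infty|u'|^2dy .$$

Let m(λ) be the mean of u on λΦ. Then ‖u‖₂²≤C(‖du‖₂²+‖m‖₂²) and Σ_{λ,s}|m(λs)−m(λ)|²≤C‖du‖₂². By nonamenability, the last sum bounds a positive multiple of ‖m‖₂². This proves the first claim.

The second claim follows from the submean inequality, both over the compact part of F and in those lifted cusps that are half-planes. The other lifted cusps are punctured discs of finitely many types. There L² forms extend holomorphically, and the maximum principle applies. ∎

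Thus dD is closed in L². Let 𝓗 be the space of closed L² 1-forms on R modulo dD. As a topological vector space it does not depend on b, and it carries the pairing ∫α∧α′.

Two trivializations as above differ by an isotopy of F that is holomorphic near the punctures. Such an isotopy is bi-Lipschitz with bounded velocity, so by Cartan's homotopy formula it acts trivially on 𝓗. The spaces 𝓗 therefore form a G-equivariant local system on B̂.

**Lemma 3.3.** *This local system has a nonzero real flat section.*

*Proof.* The module Z¹(Λ;ℓ²Λ) has dimension greater than 1. The coboundaries form a closed submodule of dimension 1.

Let γ∈Λ be the class of a loop around a puncture of F. If γ has finite order, every cocycle is a coboundary on ⟨γ⟩. Otherwise, a cocycle c is a coboundary on ⟨γ⟩ whenever c(γ) is killed by the spectral projection of γ for a small arc around 1. This condition defines a closed submodule of arbitrarily small codimension.

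Hence there is a nonzero class c∈H¹(Λ;ℓ²Λ) that is trivial at every puncture. Taking a real or imaginary part, we may assume that c is real.

On F, represent c by a compactly supported closed form with values in the local system ℓ²Λ. This is a closed L² form on R. Two choices differ by du with u locally constant near the punctures, and then u∈D. The resulting class in 𝓗 is nonzero, because H¹(Λ;ℓ²Λ) injects into H¹(F;ℓ²Λ). Since c is defined on all of Y/Λ, these classes form a flat section. ∎

### 3.2. Flat holomorphic forms

Let H_b be the space of L² holomorphic 1-forms on R_b, with ‖ω‖²=i∫ω∧ω̄. The Hodge decomposition is 𝓗=H_b⊕H̄_b. Put H=H₀.

The L² forms on R of types (1,0) and (0,1) are H⊕∂D and H̄⊕∂̄D. Define the contraction S by S(η̄+∂̄u)=∂u. For ξ of type (1,0), the form ξ+μ_bξ is closed exactly when ξ−Sμ_bξ∈H. Hence H_b consists of the forms

$$(1+\mu_b)(1-S\mu_b)^{-1}\eta,\qquad\eta\in H.\tag{3.2}$$

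The class of this form is η+Z_bη, where Z_b:H→H̄ is holomorphic in b and Z₀=0.

Let V be the space of flat sections ω of 𝓗 with ω_b∈H_b for all b∈B̂. The norm ‖ω_b‖ does not depend on b. It makes V a Hilbert space on which G acts unitarily.

The next lemma is a form of Griffiths' theorem of the fixed part. Its inequality parallels results of Liu–Su and Miyachi on extremal length.

**Lemma 3.4.** *V≠0.*

*Proof.* Write the section of Lemma 3.3 as c=ω_b+ω̄_b with ω_b∈H_b, and put ν(b)=‖ω_b‖². We compute at b=0, writing ω=ω₀ and scaling so that ν(0)=1.

Let M_bη be the complex conjugate of Z_bη. Since H_b is isotropic for ∫α∧α′, the antilinear operator M_b is self-adjoint for the real inner product ( , )=Re⟨ , ⟩. The class of ω_b is η+Z_bη with η=(1+M_b)^{-1}ω. Therefore

$$\nu(b)=\|\eta\|^2-\|M_b\eta\|^2=\big((1-M_b)(1+M_b)^{-1}\omega,\omega\big).$$

The function q(b)=i∫ω∧Z_bω is holomorphic and has real part (M_bω,ω). Expanding gives

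$$1/\nu=1+2\operatorname{Re}q-2\|Z_b\omega\|^2+4(\operatorname{Re}q)^2+O(|b|^3).$$

By Cauchy–Schwarz, at b=0 we have

$$\partial_b\partial_{\bar b}(1/\nu)=2|q'(0)|^2-2\|Z_0'\omega\|^2\le0 .$$

The centre of Δ was arbitrary, so 1/ν is constant by (3.1). The expansion then gives q′(0)=0, and hence Z₀′ω=0. So the class of ω_b has zero derivative at every point of B̂. ∎

Let ω∈V. By (3.2), b↦ω_b is holomorphic with values in L². By Lemma 3.2 and Cauchy's estimates, it is also holomorphic with values in L^∞. Flatness gives ω_b−ω₀=dw_b, where w_b∈D is holomorphic in b.

Locally on R×Δ, the function y=∫ω₀+w_b satisfies both Cauchy–Riemann equations weakly, so it is holomorphic. Thus ω extends to a closed holomorphic 1-form on R×Δ:

$$\tilde\omega=dy=\omega_b+a\,db,\qquad a=\partial_bw_b .\tag{3.3}$$

On each fibre, a∈D and da∈L^∞. In particular, ω is a holomorphic section of the relative canonical bundle of Y→B̂.

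### 3.3. Vanishing of wedge products

The next lemma replaces Gromov's cup product lemma. Its proof is in the spirit of Yamaguchi's theorem that Robin constants vary superharmonically.

**Lemma 3.5.** *For ω₁,ω₂∈V we have ω̃₁∧ω̃₂=0.*

*Proof.* Use the convention dd^c=i∂∂̄, and let

$$\theta=i\,\tilde\omega_1\wedge\overline{\tilde\omega_1}+i\,\tilde\omega_2\wedge\overline{\tilde\omega_2}.$$

This is a closed (1,1)-form. The form θ∧θ is nonnegative and vanishes exactly where ω̃₁∧ω̃₂ does. Its fibre integral is finite because a_j∈L² and ω_j∈L^∞. Write that integral as J(b) i db∧db̄.

Let θ_b be the restriction of θ to R_b. It depends smoothly on b with values in L². For real u,v∈D put

$$\ell_b(u)=\int_Ru\,\theta_b,\qquad\mathcal E_b(u,v)=\int_{R_b}du\wedge d^cv .$$

Both depend smoothly on b, and 𝓔_b is coercive by Lemma 3.2. Define

$$E(b)=\sup_{u\in C_c^\infty(R_b)}\big(2\ell_b(u)-\mathcal E_b(u,u)\big)\ge0 .$$

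This definition involves no trivialization, so E is a function on B̂. We will show that

$$\partial_b\partial_{\bar b}E\le-J.\tag{3.4}$$

Then E is constant by (3.1), so J=0 and the lemma follows.

The restriction of θ to a horizontal disc is κ i db∧db̄, where κ=|a₁|²+|a₂|². On a fibre, dκ∈L² because a_j∈L² and da_j∈L^∞. Applying Lemma 3.2 to the truncations min(κ,n) shows that κ∈D.

Let u be a smooth real function on R×Δ, supported in the product of a compact set with Δ. Put σ=θ+dd^cu and v=κ+∂_b∂_{b̄}u. The determinant of a Hermitian 2×2 matrix is at most the product of its diagonal entries, so

$$\sigma\wedge\sigma\le2v\,\sigma|_{R_b}\wedge i\,db\wedge d\bar b .$$

Also σ∧σ=θ∧θ+dd^c(2uθ+u dd^cu). Integrating along the fibres gives

$$J+\partial_b\partial_{\bar b}\big(2\ell_b(u_b)-\mathcal E_b(u_b,u_b)\big)\le2\ell_b(v_b)-2\mathcal E_b(u_b,v_b).\tag{3.5}$$

At b=0, both sides depend continuously on the 2-jet of b↦u_b∈D. Since C_c^∞(R) is dense in D, (3.5) holds at 0 for every smooth real map Δ→D.

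Apply it to the solution u_b of 𝓔_b(u_b,·)=ℓ_b. The right side vanishes, and the expression being differentiated is E(b). This proves (3.4). ∎

### 3.4. A rational first integral

Fix 0≠ω∈V. Its Λ-translates are not all proportional, since otherwise |ω_b|² would be a nonzero integrable density invariant under an infinite deck group.

By Lemma 3.5, the forms (3.3) all define one foliation. It is globally defined on Y, being given by the level sets of any nonconstant ratio ω′/ω. A *first integral* is a meromorphic function on Y that is constant along the leaves.

Near a point where ω_b≠0, the pair (y,b) is a coordinate system, and first integrals are functions of y alone. Every fibre contains such points. Hence a nonzero first integral restricts to a nonzero meromorphic function on every fibre.

We now use Poincaré series, as Gromov and Kollár did for L² sections on covers. For ω′∈V and k≥2 put

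$$P_k(\omega')=\sum_{\lambda\in\Lambda}(\lambda^*\omega')^{k}.$$

The sum Σ_λ|λ\*ω′|² is locally bounded by the submean inequality. So P_k(ω′) is a holomorphic relative k-differential on Y/Λ. Let 𝒫_k be the degree k part of the algebra generated by all these series.

In the coordinates above, each s∈𝒫_k has the form φ(y)dy^k. So s is determined by its restriction to any one fibre. Put

$$m_b(s)=\int_{F_b}|s|^{2/k}.$$

We have |P_k(ω′)|^{2/k}≤Σ_λ|λ\*ω′|². With Hölder's inequality, this gives

$$\sup_{b\in\hat B}m_b(s)<\infty .\tag{3.6}$$

Hence s|F_b has poles of order less than k at the punctures, and 𝒫_k is finite-dimensional.

**Some 𝒫_k has dimension at least two.** The power sums Σx_λ^k, k≥2, of an ℓ² sequence determine its nonzero entries. Indeed, their generating function Σ(x_λτ)²/(1−x_λτ) has its poles at τ=1/x_λ. In particular, some P_k(ω) is nonzero.

Suppose all 𝒫_k had dimension at most one. On a small disc in a fibre we could then write P_k(ω)=c_kξ^k for all k, with constants c_k and a single nonvanishing holomorphic form ξ. Each function λ\*ω/ξ would take only countably many values, so it would be constant. All translates of ω would be proportional, a contradiction.

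Fix k with dim 𝒫_k≥2.

**A lower bound.** Consider the field of Λ-invariant first integrals that are rational on every F_b. It embeds in each ℂ(F_b), and it contains a nonconstant ratio h₀ of elements of 𝒫_k. So it is the function field of a projective curve T.

For 0≠s∈𝒫_k, the quotient s/(dh₀)^k lies in this field, where d is taken along the fibres. Thus every s|F_b is the pullback of one fixed nonzero rational k-differential on T by a dominant map. It follows that

$$\inf_{b\in\hat B}m_b(s)>0.\tag{3.7}$$

**Algebraicity.** In case (b), the generator t:z↦z+2πi of G/Λ acts on 𝒫_k. Its orbits are bounded by (3.6). So 𝒫_k has a basis of elements s with t\*s=e^{2πiα}s and α∈ℝ. In case (a), take any basis and put α=0.

In both cases, write z=log f. Then

$$\Theta=e^{-\alpha z}\,s\otimes(df/f)^k$$

is a holomorphic k-canonical form on X°. The fibre integral of |Θ|^{2/k} is |f|^{−2α/k}m_b(s)|df/f|².

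By (3.6), |Θ|^{2/k} becomes integrable after multiplication by a power of min(|f|,|f|^{-1}). The submean inequality then gives polynomial growth of Θ along the boundary of a normal crossing compactification. So Θ is rational.

By (3.6) and (3.7),

$$\int_{|f|<1}|f|^{r}|\Theta|^{2/k}<\infty\iff r>2\alpha/k .$$

On the other hand, take a model on which f is a morphism to ℙ¹ and the divisors of f and Θ have normal crossings. There the conditions on r are the finitely many inequalities

$$r\operatorname{ord}_Wf+\tfrac2k\operatorname{ord}_W\Theta>-2,$$

where W runs over the components of {f=0}. The threshold is therefore rational, so α∈ℚ.

Take two basis elements s,s′. A suitable positive power h of s/s′ is then a nonconstant rational function on X whose pullback to Y is a first integral.

### 3.5. End of the proof

Resolve the indeterminacy of h and take the Stein factorization. This gives a pencil on a blow-up of X. Let K be its fibre group.

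Choose x∈Y with ω(x)≠0, lying over a general fibre of this pencil. Let 𝓛 be the component through x of the preimage of that fibre. It is K-invariant.

For every ω′∈V, the ratio ω′/ω is constant on 𝓛. Hence the closed hyperplane {ω′∈V : ω′(x)=0} consists exactly of the sections that vanish at all points of 𝓛. This hyperplane is therefore K-invariant.

Let η span its orthogonal complement. Then |η_b|² is a nonzero integrable density on R_b that is invariant under K∩Λ. So K∩Λ is finite. This proves Theorem 3.1. ∎

## 4. Computing along a pencil

The next lemma refines the normal subgroup argument behind (G). The subgroup L need not be finitely generated.

**Lemma 4.1.** *Let G→Γ→ℤ be epimorphisms with composite ψ. Suppose that N=ker ψ is finitely generated, and let K⊲G be finitely generated with ψ(K)≠0. Put L=K∩N, and let Λ and A be the images of N and L in Γ. Assume that the growth of Λ/A is not bounded by a linear function. Then*

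$$\beta(N\to\Lambda)=\begin{cases}\beta(N/L\to\Lambda)&\text{if }A=1,\\0&\text{if }A\text{ is infinite.}\end{cases}$$

*Proof.* Write K=⟨t,S₀⟩ with S₀⊂L finite, and put S_j=⋃_{|i|≤j}t^iS₀t^{-i}. The subgroups ⟨S_j⟩ exhaust L. For n∈N we have n^{-1}tn∈Lt. Applying this to finitely many generators of N gives a constant C such that

$$n^{-1}S_jn\subset\langle S_{j+Cr}\rangle\quad\text{whenever }n\text{ has length at most }r.\tag{4.1}$$

Let Z=Z¹(N;ℓ²Λ). Define ρ_j:Z→(ℓ²Λ)^{S_j} by restricting to S_j and then projecting onto the orthogonal complement of the coboundaries. For a union Ω of A-cosets, let Π_Ω be the coordinate projection onto ℓ²Ω. It commutes with the action of L. Hence Π_Ωρ_jc=0 exactly when Π_Ωc is a pointwise limit of coboundaries on ⟨S_j⟩.

Let Ω be the preimage in Λ of the ball of radius r in Λ/A. For l∈L we have

$$c(n^{-1}ln)=n^{-1}\big(c(l)+(l-1)c(n)\big).$$

Together with (4.1), this gives ker(Π_Aρ_{j+Cr})⊂ker(Π_Ωρ_j). Therefore

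$$\dim_A\overline{\Pi_\Omega\rho_jZ}\le|S_{j+Cr}|=O(r).$$

Let e be the projection onto the closure of ρ_jZ, and let d be its Λ-trace. The left side is at least

$$\operatorname{tr}_A(\Pi_\Omega e\Pi_\Omega)=d\,|\Omega/A|.$$

The growth assumption forces d=0. So ρ_j=0 for every j.

If A=1, all coboundaries vanish on L, and hence so do all cocycles. This gives the first case.

Suppose A is infinite. The cocycles vanishing on S_j form a submodule Z_j of codimension at most 1, because ρ_j=0. A cocycle vanishing on L takes values in (ℓ²Λ)^A=0. So the Z_j decrease to 0, and dim Z≤1. ∎

## 5. Proofs of Theorems A and B

By (L), we may write G=π₁X with X a surface.

**Proof of Theorem A.** Suppose b₁⁽²⁾(G)>0. By (L), a general pencil of hyperplane sections satisfies (a). Theorem 3.1 gives a pencil with K finite. The quotient G/K is nonamenable, so it is a lattice. The converse is standard. ∎

**Proof of Corollary 1.** A finitely generated group with infinitely many ends has b₁⁽²⁾>0. The lattice given by Theorem A has infinitely many ends, so it is not cocompact. It is therefore a free product of cyclic groups, and G is virtually free.

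A nontrivial free product other than ℤ/2∗ℤ/2 has infinitely many ends and no nontrivial finite normal subgroup. So if it is quasi-projective, it is a free product of cyclic groups. By Kurosh's theorem, so are its factors. Finitely generated free products of cyclic groups are quasi-projective [BM, CE2]. ∎

**Proof of Theorem B.** Suppose b₁⁽²⁾(N)>0. If some hyperbolic pencil has ψ(K)=0, then K is a finitely generated normal subgroup of infinite index in N. It is finite by (G), and we are done. Assume from now on that there is no such pencil.

*Case 1: ψ is induced by a morphism X→ℂ\*.* This includes the case b₁(G)=1, where the quasi-Albanese variety of X is ℂ\*.

The Stein factorization of the morphism is a pencil with ψ(K)=0, so it is not hyperbolic. Its base has at least two punctures. Hence the base is ℂ\*, there are no multiple fibres, and the fibre group is N.

Theorem 3.1(b) now gives another pencil, whose fibre group K meets N in a finite group. Its quotient G/K contains the nonamenable group N/(K∩N), so it is a lattice.

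*Case 2: b₁(G)≥2.* By (R) and our assumption, N is finitely generated. The commutator subgroup G′ has infinite index in N. If G′ were finitely generated, it would be finite by (G), and N would be amenable. So (R) gives a hyperbolic pencil, and this pencil has ψ(K)≠0.

The group N/(K∩N) has finite index in the lattice G/K, so it has exponential growth. Lemma 4.1 with Γ=G shows that K∩N is finite.

Conversely, let K be as in the statement. If ψ(K)=0, then K is finite and b₁⁽²⁾(G)>0, so (G) forces b₁⁽²⁾(N)=∞. Otherwise N/(K∩N) has index [ℤ:ψ(K)] in G/K, which gives the formula. ∎

## 6. Plane curves

The groups Γ_n are poly-(torsion-free abelian), so their group rings and those of their subgroups are Ore domains. For a given pencil on U, let A_n denote the image of K∩N in Γ_n.

### 6.1. Disconnected general fibre

In this case f=P(h), where h is a polynomial with connected general fibre and P has r≥2 distinct roots. Use the pencil h:U→Σ=ℂ∖P^{-1}(0), for which K⊂N. Fix n≥0 and put M=H₁(G^{(n+1)};ℚ).

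If A_n=1, then the torsion-free group Γ_n is a quotient of the free group π₁Σ. So M surjects onto the first homology of the Γ_n-cover of Σ, which has rank r−1 over ℚΓ_n. Hence δ_n=∞.

If A_n≠1, let 𝒦 be the Ore field of ℚA_n. Its K-coinvariants vanish, so H₁(K;𝒦) surjects onto H₁(KG^{(n+1)};𝒦). Thus M has finite rank over ℚA_n. But Λ_n/A_n surjects onto ℤ^{r−1}, so A_n has infinite index in Λ_n. Therefore M contains no nonzero free ℚΛ_n-module, and δ_n=0.

This proves Theorem C in this case.

### 6.2. Connected general fibre

From now on, assume that the general fibre of f is connected. The pencil f:ℂ²→ℂ has no multiple fibres, because ℂ² is simply connected. So N is the fibre group of f:U→ℂ\* and is finitely generated.

Suppose Λ_n≠1, and present N with k generators. Then

$$\delta_n=k-1-\operatorname{rank}_{\mathbb Z\Lambda_n}(\text{Fox matrix})=\beta(N\to\Lambda_n).\tag{6.1}$$

The second equality holds because Ore rank and von Neumann rank agree for these groups [Lü, Chapter 10; FLM]. Moreover,

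$$\delta_{n+1}\le\delta_n\quad\text{if }\Lambda_n\ne1.\tag{6.2}$$

This is Strebel's argument. The kernel W of Λ_{n+1}→Λ_n is torsion-free abelian. A map of free ℤW-modules that is injective after augmentation is injective, as one sees from minors. So rows that are independent over ℤΛ_n remain independent over ℤΛ_{n+1}.

Now consider a pencil with ψ(K)=dℤ≠0. The group N/(K∩N) is the kernel of Q→ℤ/d. It is the orbifold group of a cyclic branched cover T→Σ of degree d.

If A_n=1, then both the map to the torsion-free group Λ_n and all cocycles on N/(K∩N) factor through the ordinary group π₁T. An infinite Galois cover of T has first L²-Betti number −χ(T). Lemma 4.1 therefore gives:

**(6.3)** If Λ₁/A₁ has a quotient containing ℤ², then for every n≥1 we have δ_n=−χ(T) when A_n=1, and δ_n=0 otherwise.

If Λ₁=1, then G^{(1)}=G^{(2)} and all δ_n vanish. Otherwise (6.2) shows that δ₁=0 implies δ_n=0 for all n≥1. So for part (1) of Theorem C it remains to find a pencil as in (6.3) when δ₁>0.

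### 6.3. Reducible curves

Here Λ₀≠1, so δ₁>0 implies δ₀>0. The support of H₁(G′;ℂ) in the character torus then dominates Hom(Λ₀,ℂ\*), so it has positive dimension. Away from the trivial character, and up to inversion, this support is the jump locus in (A).

We obtain a hyperbolic pencil for which H₁(Q′;ℚ) is infinite-dimensional. By (2.1), ψ(K)≠0.

Since G^{(1)}=G′, the image of G^{(2)} in Q′ dies in H₁(Q′;ℚ). So Λ₁/A₁ has a quotient containing H₁(Q′)/torsion. Thus (6.3) applies, which proves (1).

In particular A₁=1, that is, K∩N dies in H₁(G′;ℚ). So δ₀ can be computed in G/(K∩N), which gives δ₀=−χ(T)=δ₁. This proves (2).

### 6.4. Irreducible curves

Here N=G′ and Λ₁=H₁(N)/torsion≅ℤ^{δ₀}. We may assume δ₀>0. The monodromy t has t−1 invertible on Λ₁, because H₁(G)=ℤ. This forces δ₀≥2.

The monodromy on H₁(N;ℚ) is semisimple [KK], and its eigenvalues are roots of unity by the monodromy theorem. Let e be its order. For j≥1, let U_j={z^j=f} be the cyclic cover of U of degree j. Then H₁(U_e)/torsion=Λ₁×ℤ.

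**Finding the pencil.** Suppose δ₁>0. The support of the ℂ[Λ₁×ℤ]-module H₁(G^{(2)};ℂ) then dominates Hom(Λ₁,ℂ\*). By (A), there is a hyperbolic pencil g′:U_e→T′ such that H¹(T′;ℂ)→H¹(N;ℂ) is onto. By (2.1), g′\*H¹(T′) does not contain ψ. So it is a hyperplane in H¹(U_e), a space of dimension δ₀+1≥3.

For two inequivalent pencils, the pulled-back subspaces of H¹ meet only in 0, since a general fibre of one dominates the base of the other. Two hyperplanes cannot do this here. So the deck group preserves g′, and g′ descends to a pencil g:U→Σ.

The fibre group of g′ has finite index in the fibre group K of g, and its image in Γ₁ meets Λ₁ trivially. Hence ψ(K)≠0 and A₁=1. Now (6.3) proves (1) and gives δ₁=−χ(T).

The surjections N→π₁T→Λ₁ give b₁(T)=δ₀. So δ₁=δ₀−1 if Σ is affine, and δ₁=δ₀−2 if Σ is compact.

**The equation.** The curve Σ is rational. It cannot omit two points of ℙ¹, since g would then be a function of f and ψ(K) would vanish.

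Extend g to a map ḡ from ℂ² minus its finitely many base points to ℙ¹. The source is simply connected, so the orbifold group of the image is trivial. Thus ḡ has at most two multiple fibres, their multiplicities are coprime, and there are none unless ḡ is onto.

The branching orders of T→Σ divide the multiplicities of the fibres of g. At most one fibre of ḡ contains C. Recall that χ(T)<0.

- *Suppose Σ=ℙ¹.* There are at least three branch points. So there are exactly three, and one of the three fibres contains C. The other two points have coprime branching orders p,q. The local monodromies generate ℤ/d and sum to zero, so d=pq and the third order is pq. The linear relation among the three fibres reads u^p+v^q=f^a w^{pq}, with u,v coprime and nonconstant.

- *Suppose Σ=ℂ.* There are at least two branch points, so ḡ has a multiple fibre and is onto. Its fibre at ∞ then has equation f^a. Hence there are exactly two branch points, their orders p,q are coprime, d=pq and a=1. The linear relation reads f=u^p+v^q.

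In both cases Riemann–Hurwitz gives δ₀=b₁(T)=(p−1)(q−1).

**The converse.** Suppose u^p+v^q=f^a w^{pq} as in the statement, with (p−1)(q−1)=δ₀. This includes the case f=u^p+v^q, where irreducibility forces u,v to be coprime and nonconstant. The formula

$$\big(u/(z^aw)^q,\ v/(z^aw)^p\big)$$

defines a nonconstant rational map from U_{pq} to the curve x^p+y^q=1. This curve has genus δ₀/2≥1, so the map is a morphism to its smooth completion. If w=1, it lands in the affine curve. Let U_{pq}→T′ be the Stein factorization, so that b₁(T′)≥δ₀.

If T′ is an elliptic curve, then δ₀=2, and δ₁≥δ₀−2 holds trivially. Otherwise the pencil is hyperbolic. By (2.1), H¹(T′) then injects into H¹(N), so the two are isomorphic. Hence the intersection of the fibre group with N dies in Λ₁.

Apply Lemma 4.1 to π₁U_{pq}. As in (6.3), it gives δ₁=−χ(T) for a finite branched cover T of T′ with b₁(T)=δ₀. So δ₁≥δ₀−2 in all cases, and δ₁=δ₀−1 when w=1.

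Together with the preceding analysis of the case δ₁>0, this proves (3) and completes the proof of Theorem C. ∎

### 6.5. Proof of Corollary 2

(1) If the general fibre of f is disconnected, use §6.1. Otherwise it is a smooth connected affine curve of degree m, so its group has at most (m−1)² generators. Apply (6.1).

(2) By [EM], δ₀ is nonzero only for parallel lines, concurrent lines, and parallel lines with one transversal. For these three families, δ_n=δ₀ is computed there. In all other cases Theorem C gives δ_n=0.

(3) Kloosterman [Kl, §6, Theorem 6.2] gives a Zariski pair of degree 12 curves with 30 cusps, both with Alexander polynomial t²−t+1. Exactly one of them has a homogeneous equation of the form 𝐹=𝑢²+𝑣³. For both curves, the Mordell–Weil group of y²=x³+𝐹 is finitely generated, of rank two.

Choose a very general line at infinity; all transversal lines give the same group G. For the curve with 𝐹=𝑢²+𝑣³, Theorem C(3) gives δ₁=1.

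For the other curve, an affine identity f=u²+v³ would need deg u>6 or deg v>4. It would then give a Mordell–Weil point whose polar locus is the line at infinity. The Mordell–Weil group is countable, so this does not happen for a very general line. Theorem C(3) gives δ₁=0. Both curves have δ₀=2. ∎
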